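# Euler hydrodynamics of the condensing asymmetric zero-range process, beyond shocks and with macroscopic condensates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Euler-scale hydrodynamic limit, for all times, of the nearest-neighbour asymmetric zero-range process with bounded concave flux. The jump rate need not be monotone. The result covers every decreasing rate with a positive limit, in particular Evans' model $g(k)=1+b/k$, and proves the 2007 prediction of Schütz and Harris. The initial profile may be any Radon measure. Condensates are controlled by a microscopic version of the compatibility condition of Bertsch, Smarrazzo, Terracina and Tesei. Attractiveness is replaced by an entropy inequality whose test function may depend on the configuration.

## 1. Problem and result

### 1.1 The model

Let $g:\mathbb N_0\to[0,\infty)$ satisfy

**(G1)** $g(0)=0$, $g(k)>0$ for $k\ge1$, and $g(k)\to1$ as $k\to\infty$.

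Put $\bar g=\sup g$. Fix $\beta\ge0$ and $\alpha=1+\beta$. The zero-range process on $\mathbb N_0^{\mathbb Z}$ has generator
$$
\mathcal Lf(\eta)=\sum_x g(\eta_x)\Big\{\alpha\,[f(\eta^{x,x+1})-f(\eta)]+\beta\,[f(\eta^{x,x-1})-f(\eta)]\Big\},
$$
where $\eta^{x,y}$ is obtained by moving a particle from $x$ to $y$. Up to reflection and a change of time unit, this covers all nearest-neighbour kernels with nonzero drift and all positive rates with a finite positive limit.

For $0\le s<1$ set
$$
w(k)=\frac1{g(1)\cdots g(k)},\quad Z(s)=\sum_{k\ge0}w(k)s^k,\quad \nu_s(k)=\frac{w(k)s^k}{Z(s)},\quad R(s)=\frac{sZ'(s)}{Z(s)} .
$$
The function $R$ is the mean of $\nu_s$ and is strictly increasing. The critical density is $\rho_c=R(1^-)$. If it is finite, these definitions extend to $s=1$. The flux is
$$
\Phi=R^{-1}\ \text{on }[0,\rho_c),\qquad \Phi=1\ \text{on }[\rho_c,\infty).
$$
We assume

**(G2)** $\Phi$ is concave; equivalently, $R$ is convex.

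Condition (G2) is automatic if $g$ is nonincreasing on $\{k\ge1\}$ (Section 2). The standard example is $g(k)=1+b/k$, which condenses for $b>2$, with $\rho_c=1/(b-2)$ [5, 7].

### 1.2 Previous results

For nondecreasing $g$ the process is *attractive*, that is, order preserving. Convergence to the entropy solution is then due to Rezakhanlou [15]; see [1] for general attractive systems in one dimension. The attractive theory has been extended to condensation caused by slow sites or disorder [10, 2] and to irregular initial data [14].

Without attractiveness, Yau's method [19] applies while the macroscopic solution is smooth. The compensated compactness method of Fritz and Tóth [6] goes beyond shocks, but it changes the model by adding a diverging microscopic viscosity. Sethuraman's 2026 notes [17] record that all-time Euler hydrodynamics has not been shown in general for non-attractive processes.

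Decreasing rates bring a second difficulty: there is no equilibrium of density above $\rho_c$. Schütz and Harris [16] predicted, from heuristics and simulations, that the conservation law with the saturated flux $\Phi$ nevertheless holds. Bahadoran, Mountford, Ravishankar and Saada [2] note that this prediction had not been established. The closest rigorous results for these rates concern diffusive scaling. They give the limit for smooth subcritical data [18] and an equation for generalized Young measures [12].

### 1.3 The theorem

Let $u_0$ be a nonnegative Radon measure on $\mathbb R$, with right-continuous primitive $U_0$. Define
$$
\Psi(v)=\sup_{0\le s<1}\{s-vR(s)\},\qquad U(\tau,z)=\sup_{v\ge0}\{U_0(z-v\tau)-\tau\Psi(v)\}. \tag{1}
$$
Let $u_\tau$ be the measure $\partial_zU(\tau,\cdot)$, and let $\rho(\tau,\cdot)$ be the density of its absolutely continuous part. Section 2 shows that
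$$
\partial_\tau u+\partial_z\Phi(\rho)=0. \tag{2}
$$
For $u_0\in L^\infty$, (1) is the classical Hopf–Lax formula [11] for the entropy solution. The empirical measure is
$$
u^N_\tau=\frac1N\sum_x\eta_x(N\tau)\,\delta_{x/N}.
$$

**Theorem.** *Assume (G1) and (G2). Take any deterministic or random initial configurations such that $u_0^N\to u_0$ vaguely in probability.*

*(a) For every $T>0$ and $f\in C_c(\mathbb R)$,*
$$
\sup_{0\le\tau\le T}|u^N_\tau(f)-u_\tau(f)|\longrightarrow0\quad\text{in probability.}
$$

*(b) For every bounded $a:\mathbb N_0\to\mathbb R$ and $f\in C_c([0,\infty)\times\mathbb R)$,*
$$
\int_0^\infty\frac1N\sum_xf\big(\tau,\tfrac xN\big)\,a(\eta_x(N\tau))\,d\tau\longrightarrow\iint f(\tau,z)\,\nu_{\Phi(\rho(\tau,z))}(a)\,dz\,d\tau\quad\text{in probability.}
$$

*The same statements hold on the ring $\mathbb Z/N\mathbb Z$, with $u_0$ extended periodically in (1).*

Part (a) contains the Schütz–Harris prediction. To my knowledge it is new even for $g(k)=1+b/k$ with smooth subcritical data, once a shock has formed. It needs no added viscosity and no local equilibrium assumption at time zero. Part (b) shows that the fluid phase has density $\min(\rho,\rho_c)$, so the remaining mass sits on sites with diverging occupation. We do not treat nonconcave fluxes or longer jumps.

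### 1.4 The ideas

For a bounded flux and measure data, the entropy inequalities do not determine the solution of (2). For example, $\rho_0\,dz+c\,\delta_0$ is a stationary entropy solution. Bertsch, Smarrazzo, Terracina and Tesei [3] found the missing *compatibility condition*: a surviving Dirac mass acts as a barrier that imposes the boundary value $u=\infty$. For a nondecreasing flux, the flux just to its right must equal $\Phi(\infty)$. This agrees with the source-and-sink heuristic of [16].

We prove this condition for the particle system (Lemma 4). Seen from a condensed particle, the system has an infinitely occupied site, and the jump rate to its right is saturated. Hence the entropy flux there vanishes.

We combine this with the argument by which De Lellis, Otto and Westdickenberg [4] showed that one entropy suffices for a convex conservation law (see also Panov [13]). They test the entropy inequality on sets defined by the primitive of the solution. Lemma 1 makes such a test possible at the microscopic level. It is a weighted, conditional form of Holley's free energy computation [8].

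## 2. The flux and the macroscopic solution

**Nonincreasing rates satisfy (G2).** This is Kaluza's argument [9]. Write $1-1/Z(s)=\sum_{n\ge1}f_ns^n$, so that $w(n)=\sum_{k=1}^nf_kw(n-k)$. Then $f_1>0$ and, by induction,
$$
f_{n+1}=\sum_{k=1}^nf_k\,w(n-k)\Big[\frac1{g(n+1)}-\frac1{g(n+1-k)}\Big]\ge0 .
$$
Thus $\log Z$ and $R$ have nonnegative Taylor coefficients, so $R$ is convex.

**Consequences of (G2).** We have $R'\ge R'(0)=1/g(1)$. The function $R$ is analytic, and it is not linear because $Z$ is not entire. So $R$ is strictly convex.

The function $\Psi$ is continuous and nonincreasing, with $\Psi(0)=1$ and $\Psi=0$ on $[g(1),\infty)$. Hence the supremum defining $U$ is attained at some $v\in[0,g(1)]$. By concavity,
$$
\Phi(\rho)=\inf_{v\ge0}\{v\rho+\Psi(v)\}.\tag{3}
$$

**Properties of $U$.** We can write
$$
U(\tau,z)=\sup_{y\le z}\ \inf_{0\le s<1}\{U_0(y)+(z-y)R(s)-\tau s\}.
$$
Therefore $U$ is nondecreasing in $z$, and for $\tau',v\ge0$,
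$$
0\le U(\tau,z)-U(\tau+\tau',z)\le\tau',\qquad U(\tau+\tau',z+v\tau')\ge U(\tau,z)-\tau'\Psi(v).\tag{4}
$$
By Stepanov's theorem $U$ is differentiable almost everywhere, with $U_z=\rho$. At a point of differentiability, (3) and (4) give $-U_\tau\le\Phi(\rho)$. If $v$ is a maximizer in (1), then $U(\tau-\varepsilon,z-v\varepsilon)\ge U(\tau,z)+\varepsilon\Psi(v)$, which gives the reverse inequality. Thus
$$
-U_\tau=\Phi(\rho)\quad\text{a.e.}\tag{5}
$$
Since $U$ is Lipschitz in $\tau$, (2) follows.

For $u_0=\rho_0\,dz+c\,\delta_0$, formula (1) gives $u_\tau(\{0\})=\big(c-(1-\Phi(\rho_0))\tau\big)_+$. This is the decay law selected by the compatibility condition in [3, §1.2].

## 3. Reductions and notation

Construct the process from Poisson clocks of rate $(\alpha+\beta)\bar g$ at each site. There is a constant $V\ge g(1)$ such that, with probability tending to one, neither a discrepancy between two coupled systems nor the edge of the occupied region travels farther than $VTN$ in time $TN$.

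This reduces the ring to the line. For a fixed short macroscopic time, each half of the ring can be coupled to the process on $\mathbb Z$ with periodic initial data. One then iterates using the Markov property. The semigroup property of $u_\tau$ follows from the theorem on $\mathbb Z$ and the Markov property.

On $\mathbb Z$, Skorokhod representation and conditioning reduce the theorem to deterministic initial configurations $\eta^N$. By finite propagation speed, which also holds for (1), we may delete the particles outside $[-AN,AN]$, where $A$ is large and $u_0(\{\pm A\})=0$. Then $u_0^N\to u_0$ weakly, and the number of particles is at most $mN$ for a fixed integer $m$. Normalize $U_0(z)=u_0((-\infty,z])$, so that $U\ge0$.

We make two more changes, which affect the process only on an event of vanishing probability. We suppress jumps out of $\Lambda=[-N^2,N^2]\cap\mathbb Z$ and work on the finite set
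$$
\Omega=\Big\{\eta\in\mathbb N_0^\Lambda:\sum_x\eta_x\le mN\Big\}.
$$
We also start from $\eta^N$ with probability $1-1/N$, and from the uniform law on $\Omega$ otherwise. The law of $\eta(t)$ is now smooth in $t$ and strictly positive on $\Omega$ for all $t\ge0$.

Fix integers $T\ge2$ and $L>A+VT$, and put $D=[0,T]\times[-L,L]$. Write
$$
\langle X_x\rangle=\langle X_x\rangle_L=\frac1{N^2}\int_0^{TN}\sum_{-LN\le x<LN}E[X_x(t)]\,dt .
$$
Thus $\langle1\rangle=2LT$ and $\langle\eta_x\rangle\le mT$. For $X\ge0$ and $|i|\le N$ we have $\langle X_{x+i}\rangle_L\le\langle X_x\rangle_{L+1}$. Constants $C$ may depend on $g,\beta,m,T,L$, but not on $N$.

**Conditional quantities.** At a fixed time $t$, let $\mathcal F_x=\sigma(\eta_y:y\le x)$ and
$$
h_x=\sum_{y\le x}\eta_y,\qquad \pi_x(k)=P(\eta_x=k\mid\mathcal F_{x-1}).
$$
Define
$$
S_x=\mathcal S(\pi_x),\qquad\text{where }\ \mathcal S(\pi)=\sum_k\pi(k)\log\frac{\pi(k)}{w(k)},
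$$
$$
r_x=\frac{g(\eta_x+1)\,\pi_x(\eta_x+1)}{\pi_x(\eta_x)},\qquad s_x=E[g(\eta_{x+1})\mid\mathcal F_x]\in[0,\bar g].
$$
Both $r_x$ and $s_x$ are $\mathcal F_x$-measurable, and both vanish exactly when $h_x=mN$. Moreover,
$$
E[r_x\mid\mathcal F_{x-1}]=s_{x-1}.\tag{6}
$$
Let $q(r)=r\log r-r+1$ and $d(r|s)=r\log(r/s)-r+s$, with $0\log0=0$ and $d(0|0)=0$. Both functions are nonnegative, and
$$
r\log s-s+1=q(r)-d(r|s).\tag{7}
$$
The dissipation and the entropy flux are
$$
d_x=d(r_x|s_x),\qquad Q_x=\alpha\,[q(r_x)-d_x]-\beta\, q(s_x).
$$

**Three elementary bounds.** First, for every $\varepsilon>0$,
$$
|r-s|+|q(r)-q(s)|\le\varepsilon+C_\varepsilon\,d(r|s)\qquad(r\ge0,\ 0\le s\le\bar g).\tag{8}
$$
For large $r$, use $d(r|s)\ge\frac12r\log r$. For bounded $r$, use $d(r|s)\ge(\sqrt r-\sqrt s)^2$ and uniform continuity.

Second, give the probability measures on $\mathbb N_0$ the $\ell^1$ topology, and write $\bar\pi$ for the mean of $\pi$. The sets $\mathcal P_K=\{\bar\pi\le K\}$ are compact. We have $\log w(k)=o(k)$, and $-a\log a\le a\sqrt k+e^{-\sqrt k}$ for $0\le a\le1$. Hence the series $\mathcal S$ converges uniformly on each $\mathcal P_K$, is continuous there, and satisfies
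$$
|\mathcal S(\pi)|\le\varepsilon\bar\pi+C_\varepsilon.\tag{9}
$$

Third, (7) gives $Q_x\le C(1+r_x)$. So for every $\mathcal F_{x-1}$-measurable $F\ge0$,
$$
E[F|S_x|]\le C\,E[F(1+\eta_x)],\qquad E[FQ_x]\le C\,E[F],\qquad Q_x+\alpha d_x\ge-C.\tag{10}
$$

## 4. An entropy inequality with random weights

**Lemma 1.** *Let $x$ be an interior site of $\Lambda$. Let $F\ge0$ be a function of $t$ and $(\eta_y)_{y\le x-2}$ that is $C^1$ in $t$. Then*
$$
\frac d{dt}E[FS_x]\le E\big[(\partial_tF+\mathcal LF)\,S_x\big]+E\big[F\,(Q_{x-1}-Q_x-\alpha d_x)\big].
$$

*Proof.* Write $\xi=(\eta_y)_{y<x}$ and $k=\eta_x$. Let $\mu$ be the law of $\xi$, and $\pi_\xi$ the conditional law of $k$. Put $\ell(\xi,k)=\log(\pi_\xi(k)/w(k))$, so that $E[FS_x]=E[F\ell]$. Since $\sum_k\partial_t\pi_\xi(k)=0$, we have $E[F\partial_t\ell]=0$.

Denote values after a jump by primes, and use
$$
F'\ell'-F\ell=(F'-F)\ell+F'(\ell'-\ell).
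$$
The function $\mathcal LF$ depends only on $t$ and $\xi$. So the first summand, together with $\partial_tF$, gives $E[(\partial_tF+\mathcal LF)S_x]$. We compute the contribution of $F'(\ell'-\ell)$ for each type of jump.

*Jumps within $\{y<x\}$.* Such a jump $\xi\to\xi'$ has a rate that does not depend on $k$. Averaging $\ell'-\ell$ over $k$ gives
$$
\sum_k\pi_\xi(k)\log\frac{\pi_{\xi'}(k)}{\pi_\xi(k)}\le0 .
$$
These jumps contribute at most zero. All remaining jumps leave $F$ unchanged.

*Jumps between $x-1$ and $x$.* For $\xi$ with fewer than $mN$ particles, let $\xi^+$ be $\xi$ with a particle added at $x-1$. Let
$$
\hat\pi_\xi(k)=\frac{g(k+1)\pi_\xi(k+1)}{s_{x-1}(\xi)}.
$$
This is a probability measure with the same support as $\pi_{\xi^+}$. The jump $(\xi^+,k)\to(\xi,k+1)$ has probability flow $\alpha\,\mu(\xi)\,r_{x-1}(\xi)\,\pi_{\xi^+}(k)$, and it changes $\ell$ by
$$
\log s_{x-1}(\xi)+\log\frac{\hat\pi_\xi(k)}{\pi_{\xi^+}(k)} .
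$$
The reverse jump has flow $\beta\,\mu(\xi)\,s_{x-1}(\xi)\,\hat\pi_\xi(k)$ and makes the opposite change. Sum over $k$ and use the nonnegativity of relative entropy. The two jumps contribute at most
$$
E\big[F\,(\alpha r_{x-1}-\beta s_{x-1})\log s_{x-1}\big].
$$

*Jumps between $x$ and $x+1$.* The jump $(\xi,k+1)\to(\xi,k)$ has flow $\alpha\,\mu(\xi)\pi_\xi(k)\,r_x(\xi,k)$, and it changes $\ell$ by $-\log r_x(\xi,k)$. The reverse jump has flow $\beta\,\mu(\xi)\pi_\xi(k)\,s_x(\xi,k)$. Together they contribute
$$
E\big[F\,(\beta s_x-\alpha r_x)\log r_x\big].
$$

Other jumps do not change $\ell$. Add the last two displays and the term $(\alpha-\beta)E[F(r_x-s_{x-1})]$, which is zero by (6). By (7) the sum is
$$
\alpha E\big[F\{q(r_{x-1})-d_{x-1}-q(r_x)\}\big]+\beta E\big[F\{q(s_x)-d(s_x|r_x)-q(s_{x-1})\}\big].
$$
Dropping $d(s_x|r_x)\ge0$ gives the claim. ∎

## 5. Local equilibrium

Define
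$$
\Delta_x=|r_x-s_x|+|r_{x+1}-s_x|+|Q_x-q(s_x)| .
$$

**Lemma 2.** *We have $\langle d_x\rangle\le C/N$. There are numbers $\varepsilon_M\to0$ such that*
$$
\frac1M\sum_{i=1}^M\big\langle(1+\eta_x)\,\Delta_{x+i}\big\rangle\le\varepsilon_M\qquad\text{for all }N>M.\tag{11}
$$
*In particular $\langle\Delta_x\rangle\to0$.*

*Proof.* Take $F=1$ in Lemma 1, sum over $|x|\le LN$, and integrate over $[0,TN]$. The fluxes telescope, and by (10) the boundary terms are at most $CN$. This gives $\langle d_x\rangle\le C/N$.

Since there are at most $mN$ particles, for $N>M$ we get
$$
\sum_{i=1}^{M+1}\langle(1+\eta_x)\,d_{x+i}\rangle_L\le(M+1+mN)\,\langle d_x\rangle_{L+1}\le C.\tag{12}
$$
Put $W=1+\eta_x$ and $d'_y=d(r_{y+1}|s_y)$. Note that $d(r|s)=q(r)-q(s)-(r-s)\log s$. For $y\ge x$, (6) and (8) therefore give
$$
E[Wd'_y]=E\big[W\{q(r_{y+1})-q(s_y)\}\big]\le E\big[W\{\varepsilon+C_\varepsilon d_{y+1}+q(s_{y+1})-q(s_y)\}\big].
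$$
Sum over $y=x+1,\dots,x+M$. The bounded terms $q(s_y)$ telescope, so (12) yields
$$
\frac1M\sum_{i=1}^M\big\langle(1+\eta_x)(d_{x+i}+d'_{x+i})\big\rangle\le C\varepsilon+\frac{C_\varepsilon}M .
$$
Finally, $Q_y-q(s_y)=\alpha[q(r_y)-q(s_y)-d_y]$. So (8) gives $\Delta_y\le\varepsilon'+C_{\varepsilon'}(d_y+d'_y)$ for every $\varepsilon'>0$, and (11) follows. The last assertion follows from (11) with $L+1$ in place of $L$. ∎

Write $\sigma(s)=\mathcal S(\nu_s)=R(s)\log s-\log Z(s)$.

**Lemma 3.** *Every subsequence has a further subsequence along which the following holds. There is a finite measure $\Gamma(d\tau,dz,dH,ds)$ on $D\times[0,m]\times[0,1]$, with Lebesgue marginal on $D$ and $\int R(s)\,d\Gamma<\infty$, such that:*

*(i) The distribution of $(t/N,x/N,h_x/N,\pi_x)$ under $\langle\cdot\rangle$ converges weakly to that of $(\tau,z,H,\nu_s)$ under $\Gamma$.*

*(ii) For all $f\in C(D\times[0,m])$, all bounded $a$, and all fixed integers $i,i'$,*
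$$
\Big\langle f\Big(\frac tN,\frac xN,\frac{h_{x-i'}}N\Big)\,a(\eta_{x-i})\,Y_x\Big\rangle\longrightarrow\int f(\tau,z,H)\,\nu_s(a)\,Y(s)\,d\Gamma,
$$
*where $(Y_x,Y(s))$ is any of $(1,1)$, $(S_x,\sigma(s))$, $(Q_x,q(s))$.*

*Proof.* Consider the distributions of $(t/N,x/N,h_x/N,\pi_x,S_x)$. Since $\langle\bar\pi_x\rangle\le mT$, they give mass at most $mT/K$ to the complement of the compact set $\{\pi\in\mathcal P_K,\ S=\mathcal S(\pi)\}$. So they converge along a subsequence. In the limit, $S=\mathcal S(\pi)$ and $\bar\pi$ is integrable.

The function
$$
e(\pi)=\sum_k\big|g(k+1)\pi(k+1)-\pi(g)\,\pi(k)\big|
$$
is bounded and continuous, and
$$
e(\pi_{x+1})=E\big[\,|r_{x+1}-s_x|\ \big|\ \mathcal F_x\big].\tag{13}
$$
By Lemma 2 the limit is concentrated on $\{e=0\}$. If $e(\pi)=0$ and $s=\pi(g)$, then $\pi(k)=\pi(0)w(k)s^k$. Hence $s\le1$ and $\pi=\nu_s$. This defines $\Gamma$ and proves (i).

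For (ii), we first approximate $Y_x$ in $L^1(\langle\cdot\rangle)$ by a continuous function of $s_{x-1}=\pi_x(g)$. Lemma 2 gives $\langle|s_x-s_{x-1}|\rangle\to0$, and hence $\langle|Q_x-q(s_{x-1})|\rangle\to0$. By (9), the variables $S_x$ are uniformly integrable. So for $\tilde\sigma\in C[0,\bar g]$,
$$
\langle|S_x-\tilde\sigma(s_{x-1})|\rangle\to\int|\sigma-\tilde\sigma|\,d\Gamma ,
$$
and the right side can be made arbitrarily small.

It thus suffices to treat $Y_x=Y(s_{x-1})$ with $Y$ continuous. With vanishing error we may replace $s_{x-1}$ by $s_{x-i-1}$, and $h_{x-i'}/N$ by $h_{x-i-1}/N$. Conditioning on $\mathcal F_{x-i-1}$ then turns $a(\eta_{x-i})$ into $\pi_{x-i}(a)$. Shift the index by $i$ and apply (i). ∎

## 6. The microscopic compatibility condition

Lemma 3 describes a typical site. It gives no information near the condensates, which may carry a positive fraction of the mass on a vanishing fraction of the sites. The next lemma supplies that information.

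**Lemma 4.**
$$
\lim_{M\to\infty}\ \limsup_{K\to\infty}\ \limsup_{N\to\infty}\ \frac1M\sum_{i=1}^M\big\langle(\eta_x-K)_+\,|Q_{x+i}|\big\rangle=0 .
$$

*Proof.* **Step 1: the jump rate to the right of a condensate is saturated.** We claim that for each $i\ge0$,
$$
\big\langle(\eta_x-K)_+\,(1-g(\eta_{x+i}))\big\rangle\to0\qquad\text{as }N,K\to\infty.\tag{14}
$$

Work on the compact space $(\mathbb N_0\cup\{\infty\})^{\mathbb Z}$, with $g(\infty)=1$ and $\infty\pm1=\infty$. By (G1), $\mathcal L$ maps continuous cylinder functions to continuous cylinder functions. Let $\vartheta_x$ denote the shift, and extend configurations by zero outside $\Lambda$. The measures
$$
f\mapsto\langle(\eta_x-K)_+\,f(\vartheta_x\eta)\rangle
$$
have mass at most $mT$. Let $\mathfrak m$ be any limit point as $N,K\to\infty$. It is concentrated on $\{\eta_0=\infty\}$.

Let $f$ be a continuous cylinder function. Dynkin's formula and the bound $\sum_x\eta_x\le mN$ give
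$$
\big|\big\langle\mathcal L\big[(\eta_x-K)_+\,f\circ\vartheta_x\big]\big\rangle\big|\le\frac{2m\|f\|_\infty}N .
$$
Also,
$$
\big|\mathcal L\big[(\eta_x-K)_+\,f\circ\vartheta_x\big]-(\eta_x-K)_+\,(\mathcal Lf)\circ\vartheta_x\big|\le C_f\,\mathbf 1_{\{\eta_x\ge K\}},
$$
and $\langle\mathbf 1_{\{\eta_x\ge K\}}\rangle\le mT/K$. Hence $\mathfrak m(\mathcal Lf)=0$. This extends to all bounded cylinder functions, since each is a bounded pointwise limit of continuous functions of the same coordinates.

The set $I=\{y:\eta_y=\infty\}$ is not changed by jumps. Take $f=\psi(I)\min(\eta_y,J)$, where $\psi$ depends on finitely many sites. Then
$$
\mathcal Lf=\psi(I)\Big[\big(\alpha g(\eta_{y-1})+\beta g(\eta_{y+1})\big)\mathbf 1_{\{\eta_y<J\}}-(\alpha+\beta)\,g(\eta_y)\mathbf 1_{\{\eta_y\le J\}}\Big].
$$
Let $J\to\infty$. The bounded conditional expectations $\gamma_y=\mathfrak m[g(\eta_y)\mid I]$ then satisfy, $\mathfrak m$-almost everywhere,
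$$
\alpha\gamma_{y-1}+\beta\gamma_{y+1}=(\alpha+\beta)\gamma_y\quad(y\notin I),\qquad \gamma_y=1\quad(y\in I).
$$
Consider the nearest-neighbour walk that steps left with probability $\alpha/(\alpha+\beta)>1/2$. Started at $i\ge0$, it hits $I$ almost surely, because $0\in I$. Optional stopping gives $\gamma_i=1$. Thus $\mathfrak m(1-g(\eta_i))=0$, which proves (14).

**Step 2: values $s>1$ are controlled by $e(\pi)$.** We claim that
$$
(\pi(g)-1)_+\le2\varepsilon+C_\varepsilon\,e(\pi).\tag{15}
$$
Choose $k_0$ such that $g(k)\le1+\varepsilon$ for $k>k_0$, and suppose $s=\pi(g)\ge1+2\varepsilon$. Summing $s\pi(k)-g(k+1)\pi(k+1)$ over $k\ge k_0$ gives $\varepsilon\,\pi([k_0,\infty))\le e(\pi)$. Also $\pi(k)\le\bar g\,\pi(k+1)+e(\pi)$ for every $k$. Downward induction from $k_0$ gives $1\le C_\varepsilon e(\pi)$. Since $s\le\bar g$, (15) follows.

**Step 3: conclusion.** On $[0,\bar g]$ we have $q(s)\le(s-1)^2\le\bar g\,|1-s|$. Hence
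$$
|Q_y|\le\Delta_y+\bar g\,(1-s_y)+2\bar g\,(s_y-1)_+ .
$$
Take $y=x+i$, multiply by the $\mathcal F_y$-measurable weight $(\eta_x-K)_+$, and average. In the middle term $s_y$ may be replaced by $g(\eta_{y+1})$, so that term tends to zero by (14). By (15), (13) and (11), the other two terms, averaged over $1\le i\le M$, are at most $C\varepsilon+C_\varepsilon\varepsilon_M$. Let $M\to\infty$ and then $\varepsilon\to0$. ∎

## 7. Comparison with smooth supersolutions

From now on, fix a subsequence and a measure $\Gamma$ as in Lemma 3.

**Proposition 5.** *Let $\zeta,\phi\in C^\infty(D)$, and put $j=-\zeta_\tau$ and $p=\zeta_z$. Suppose that for some $\delta>0$,*
$$
\delta\le\phi\le1-\delta,\qquad j\le\phi-\delta,\qquad p\ge R(\phi).\tag{16}
$$
*Suppose also that $\zeta\ge0$ on $D$, that $\zeta\ge m$ on $\{\tau=T\}\cup\{z=L\}$, and that for all large $N$,*
$$
\zeta(0,z)\ge\frac1N\sum_{y\le Nz}\eta^N_y\qquad(|z|\le L).
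$$
*Then $H\le\zeta(\tau,z)$ holds $\Gamma$-almost everywhere.*

*Proof.* **Step 1: an algebraic inequality.** Put $\kappa=\delta^2/\bar g$, and define smooth functions on $D$ by
$$
c=\log Z(\phi)-p\log\phi+\kappa,\qquad \tilde c=j\log\phi-\phi+1 .
$$
Since $j\le\phi<1$, we have $\tilde c\ge q(\phi)\ge0$. We claim that for every $s\in[0,1]$ with $R(s)<\infty$,
$$
B:=(j-s)(\sigma(s)+c)+(R(s)-p)(q(s)-\tilde c)\le-\frac{\delta\kappa}2.\tag{17}
$$

Set $\mathcal H=\sigma(s)-R(s)\log\phi+\log Z(\phi)$. Since $\sigma'(s)=R'(s)\log s$,
$$
\mathcal H=\int_\phi^sR'(a)\log\frac a\phi\,da,\qquad d(s|\phi)=\int_\phi^s\log\frac a\phi\,da .
$$
By (G2) we have $\mathcal H\ge d(s|\phi)/\bar g\ge(s-\phi)^2/(2\bar g)$, and
$$
(s-\phi)\mathcal H-(R(s)-R(\phi))\,d(s|\phi)=\frac12\int_\phi^s\!\!\int_\phi^s\big(R'(a)-R'(a')\big)\log\frac a{a'}\,da\,da'\ge0.\tag{18}
$$
Next,
$$
\sigma(s)+c=\mathcal H+\kappa+(R(s)-p)\log\phi,\qquad q(s)-\tilde c=d(s|\phi)+(s-j)\log\phi .
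$$
The terms containing $\log\phi$ cancel in $B$. Using (16) and then (18),
$$
B=(j-s)(\mathcal H+\kappa)+(R(s)-p)\,d(s|\phi)\le-\delta\mathcal H-\delta\kappa+\kappa|s-\phi| .
$$
Finally,
$$
\kappa|s-\phi|\le\frac{\delta\kappa}2+\frac{\kappa(s-\phi)^2}{2\delta}\le\frac{\delta\kappa}2+\delta\mathcal H .
$$
This proves (17).

**Step 2: the weighted entropy balance.** Fix $\lambda>0$ and an integer $i\ge1$. Set
$$
F_x=\exp\Big\{\lambda\Big(\frac{h_{x-i-1}}N-\zeta\Big(\frac tN,\frac xN\Big)\Big)\Big\}\le e^{\lambda m}.
$$
Let $c_x$ and $\tilde c_x$ be the values of $c$ and $\tilde c$ at $(t/N,x/N)$. Put $P_x=Q_x-\tilde c_{x+1}$ and $\mathcal D=\partial_t+\mathcal L$. In the rest of the proof, $C$ may depend on $\zeta,\phi,\delta$, but **not on $\lambda$ or $i$**. The symbol $o(1)$ refers to $N\to\infty$ with all other parameters fixed.

Apply Lemma 1, sum over $-LN\le x<LN$, and sum by parts:
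$$
\begin{aligned}
\frac d{dt}\sum_xE[F_x(S_x+c_x)]\le{}&\sum_xE\Big[(\mathcal DF_x)(S_x+c_x)+(F_{x+1}-F_x)P_x+\frac CNF_x\Big]\\
&+E[F_{-LN}P_{-LN-1}]-E[F_{LN}P_{LN-1}].
\end{aligned}
$$
Integrate over $[0,TN]$ and divide by $N$. We bound the boundary terms using (10).

- At $t=TN$ all $F_x\le1$. At $t=0$ this holds with probability at least $1-1/N$. Each of the two terms is at most $C\,E[\max_xF_x]\le C+o(1)$ in absolute value.
- With probability $1-o(1)$, no particle reaches $-LN$ by time $TN$, and then $F_{-LN}\le1$. Since $F_{-LN}$ is $\mathcal F_{-LN-2}$-measurable, the left boundary term is at most $C+o(1)$.
- We have $F_{LN}\le1$ and $-P_{LN-1}\le C+\alpha d_{LN-1}$. By Lemma 2 the right boundary term is at most $C$.

Therefore
$$
-C-o(1)\le\big\langle N(\mathcal DF_x)(S_x+c_x)\big\rangle+\big\langle N(F_{x+1}-F_x)P_x\big\rangle+C\langle F_x\rangle.\tag{19}
$$

**Step 3: passage to the limit.** Let $F=e^{\lambda(H-\zeta)}$. Uniformly,
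$$
N\mathcal DF_x=\lambda F_x\big[j-\alpha g(\eta_{x-i-1})+\beta g(\eta_{x-i})\big]+o(1).
$$
Recall that $\nu_s(g)=s$ and $\alpha-\beta=1$. By Lemma 3, the first average in (19) tends to $\lambda\int F\,(j-s)(\sigma(s)+c)\,d\Gamma$. Also $\langle F_x\rangle\to\int F\,d\Gamma$.

For the second average, fix $K\ge\max p$. On $\{\eta_{x-i}\le2K\}$ we have, uniformly,
$$
N(F_{x+1}-F_x)=\lambda F_x(\eta_{x-i}-p)+o(1).
$$
By Lemma 3 this part of the average tends to
$$
\lambda\int F\sum_{k\le2K}(k-p)\,\nu_s(k)\,(q(s)-\tilde c)\,d\Gamma .
$$
On $\{\eta_{x-i}>2K\}$ we have
$$
0\le N(F_{x+1}-F_x)\le2\lambda e^{\lambda m}(\eta_{x-i}-K)_+ .
$$
Since $\tilde c\ge0$, this part is at most $2\lambda e^{\lambda m}\langle(\eta_x-K)_+|Q_{x+i}|\rangle_{L+1}$.

Average (19) over $1\le i\le M$. Let $N$, then $K$, then $M$ tend to infinity. The condensate term vanishes by Lemma 4. The truncated integral converges because $R\in L^1(\Gamma)$. Using (17), we obtain
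$$
-C\le\lambda\int FB\,d\Gamma+C\int F\,d\Gamma\le\Big(C-\frac{\lambda\delta\kappa}2\Big)\int e^{\lambda(H-\zeta)}\,d\Gamma .
$$
Neither $C$ nor $\Gamma$ depends on $\lambda$. Letting $\lambda\to\infty$ gives $\Gamma(H>\zeta)=0$. ∎

## 8. Proof of the theorem

Let $H^N(\tau,z)=u^N_\tau((-\infty,z])$ and $D'=[0,T-1]\times[-L,L-1]$. Disintegrate $\Gamma=\Gamma_{\tau,z}\,d\tau\,dz$.

**Upper bound.** Fix $0<\varepsilon<1/2$. Let $\zeta^0(\tau,z)$ be the average of $U(\tau+\tau',z+z')$ against a smooth probability density supported in $(0,\varepsilon)\times(\varepsilon,2\varepsilon)$. Then $\zeta^0\ge0$ and
$$
U(\tau,z+\varepsilon)-\varepsilon\le\zeta^0(\tau,z)\le U(\tau,z+2\varepsilon).
$$
The inequalities (4) survive averaging. By (3), the functions $j^0=-\zeta^0_\tau$ and $p^0=\zeta^0_z\ge0$ therefore satisfy $0\le j^0\le\Phi(p^0)\le1$.

Choose a smooth nondecreasing $\omega$ with $\omega=0$ on $(-\infty,-1]$ and $\omega(0)=m$. Set
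$$
\zeta=\zeta^0+2\varepsilon\big[1+\tau+R(\tfrac12)(z+L)\big]+\omega(\tau-T)+\omega(z-L),\qquad \phi=(1-2\varepsilon)j^0+\varepsilon .
$$
Then $\varepsilon\le\phi\le1-\varepsilon$ and $j\le j^0-2\varepsilon\le\phi-\varepsilon$. Since $\Phi$ is nondecreasing and concave,
$$
\Phi(p)\ge\Phi\big((1-2\varepsilon)p^0+2\varepsilon R(\tfrac12)\big)\ge\phi .
$$
So (16) holds with $\delta=\varepsilon$.

By weak convergence, for large $N$ and all $|z|\le L$,
$$
\frac1N\sum_{y\le Nz}\eta_y^N\le U_0(z+\varepsilon)+\varepsilon\le\zeta(0,z).
$$
The remaining hypotheses of Proposition 5 hold by construction, so $H\le\zeta$ almost everywhere. On $D'$ we have $\zeta\le U(\tau,z+2\varepsilon)+C\varepsilon$. Letting $\varepsilon\to0$ gives
$$
H\le U(\tau,z)\qquad\Gamma\text{-a.e. over }D'.\tag{20}
$$

**Lower bound.** The functions $EH^N$ are uniformly bounded and nondecreasing in $z$. They are uniformly Lipschitz in $\tau$, because
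$$
-\partial_\tau EH^N(\tau,z)=E\big[\alpha g(\eta_x(N\tau))-\beta g(\eta_{x+1}(N\tau))\big],\qquad x=\lfloor Nz\rfloor .
$$
Along a further subsequence they converge in $C([0,T];L^1(-L,L))$ to a function $\bar H$ with $\bar H(0,\cdot)=U_0$.

Apply Lemma 3 with $a=1$, with $a=g$, and with $a(k)=\min(k,K)$, letting $K\to\infty$ in the last case. In the sense of distributions,
$$
\bar H=\int H\,d\Gamma_{\tau,z},\qquad-\partial_\tau\bar H=\int s\,d\Gamma_{\tau,z},\qquad\partial_z\bar H\ge\int R(s)\,d\Gamma_{\tau,z}.\tag{21}
$$
Since $s-vR(s)\le\Psi(v)$, it follows that $(\partial_\tau+v\partial_z)\bar H\ge-\Psi(v)$ for all $v\ge0$. Integrating along lines gives
$$
\bar H(\tau,z)\ge U_0(z-v\tau)-\tau\Psi(v)
$$
for almost every $(\tau,z)\in D$ with $z-v\tau>-L$.

Because $U_0$ is nondecreasing and $\Psi$ is continuous, the supremum in (1) may be taken over rational $v\in[0,g(1)]$. Thus $\bar H\ge U$ almost everywhere on $\{z>-L+g(1)T\}$. On the rest of $D$ we have $z<-A$, so $U=0\le\bar H$. Together with (20) and (21), this yields
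$$
H=U(\tau,z)\qquad\Gamma\text{-a.e. over }D'.\tag{22}
$$

**Part (a).** Approximate $U$ in $L^1(D')$ by continuous functions. Then Lemma 3(i) and (22) give
$$
E\iint_{D'}|H^N-U|\,d\tau\,dz\to0.\tag{23}
$$
Every subsequence has a further subsequence along which (23) holds, so it holds along the full sequence.

A jump changes $H^N(\tau,\cdot)$ by at most $N^{-2}$ in $L^1(-L,L)$. The number of relevant jumps in a macroscopic time interval of length $\varepsilon$ is dominated by a Poisson variable of mean $C\varepsilon N^2$. Partition $[0,T-1]$ into intervals of length $\varepsilon$ and use (4). With probability tending to one,
$$
\sup_{\tau\le T-1}\|H^N(\tau,\cdot)-U(\tau,\cdot)\|_{L^1(-L,L-1)}\le C\varepsilon+\frac1\varepsilon\iint_{D'}|H^N-U| .
$$
So the left side tends to zero in probability. Since $T$ and $L$ can be taken arbitrarily large, integration by parts proves (a) for $f\in C^1_c(\mathbb R)$. The bound on the total mass extends it to $C_c(\mathbb R)$.

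**Part (b).** By (5), (21) and (22), for almost every $(\tau,z)\in D'$,
$$
\int s\,d\Gamma_{\tau,z}=\Phi(\rho),\qquad\int R(s)\,d\Gamma_{\tau,z}\le\rho .
$$
If $\Phi(\rho)=1$, then $s=1$ almost surely, because $s\le1$. Otherwise $R(\Phi(\rho))=\rho$, and strict convexity of $R$ forces $s=\Phi(\rho)$ almost surely.

As in (23), it follows that $\pi_{\lfloor Nz\rfloor}(a)$, evaluated at time $N\tau$, converges to $\nu_{\Phi(\rho(\tau,z))}(a)$ in $L^1(P\otimes d\tau\,dz)$ on $D'$.

At each fixed time, the variables $a(\eta_x)-\pi_x(a)$ are bounded martingale differences for the filtration $(\mathcal F_x)$. Hence
$$
\frac1N\sum_xf\big(\tau,\tfrac xN\big)\,\big[a(\eta_x)-\pi_x(a)\big]
$$
has $L^2$ norm $O(N^{-1/2})$, uniformly in $\tau$. This proves (b). ∎
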